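\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{hypo}[theo]{Hypothesis}
\newcommand{\F}{\mathbb F}
\newcommand{\reg}{\operatorname{reg}}
\let\le=\leqslant
\let\ge=\geqslant

\title[Small centralizers and the Fitting series]{Coprime actions with small centralizers\\ and the Fitting series of finite groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a finite group $A$ act on a finite soluble group $G$ of coprime order, and let $l$ be the length of the longest chain of subgroups of $A$. We prove that the index of the $l$th Fitting subgroup $F_l(G)$ is at most $|C_G(A)|^{c}$, where $c$ depends only on $A$. We also prove that if $C_G(A)$ has rank $r$, then the index of $F_{l+2}(G)$ is bounded in terms of $|A|$ and $r$. For every $A\ne1$ the subscripts $l$ and $l+2$ are the smallest possible. For soluble $A$, bounds for the index were known earlier with subscript $2l+1$ in the first case (Turull, Hartley and Isaacs), and with a subscript exponential in $l$ in the second (Khukhro and Mazurov).
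\end{abstract}

\maketitle

\section{Introduction}

The Fitting series of a finite group $G$ starts with $F_0(G)=1$, and $F_{i+1}(G)/F_i(G)$ is the Fitting subgroup of $G/F_i(G)$. For soluble $G$ its length is the Fitting height $h(G)$. Suppose that a group $A$ acts on a soluble group $G$ \textit{coprimely}, that is, by automorphisms and with $(|A|,|G|)=1$. Let $\alpha(A)$ be the number of prime factors of $|A|$ counting multiplicities. For soluble $A$, Thompson \cite{Th} bounded $h(G)$ in terms of $\alpha(A)$ and $h(C_G(A))$. Turull \cite{Tu84} and Hartley and Isaacs \cite{HI} proved, again for soluble $A$, that the index of $F_{2\alpha(A)+1}(G)$ is bounded in terms of $|A|$ and $|C_G(A)|$.

The subscript $2\alpha(A)+1$ can be lowered to $\alpha(A)$ when $A$ has prime order \cite{HM,Pe} or is cyclic of prime-power order \cite{HT}. The aim of this paper is to find the best subscript for every finite group $A$, soluble or not. Let $l(A)$ be the largest $l$ for which there is a chain of subgroups $1=A_0<\dots<A_l=A$. Then $l(A)\le\alpha(A)$, with equality for soluble $A$.

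\begin{theo}\label{t1}
For every finite group $A$ there is a number $c(A)$ such that, whenever $A$ acts coprimely on a finite soluble group $G$,
$$|G:F_{l(A)}(G)|\le |C_G(A)|^{c(A)}.$$
\end{theo}

The second result concerns rank. A finite group has \textit{rank} at most $r$ if all its subgroups can be generated by $r$ elements. For soluble $A$, Khukhro and Mazurov \cite{KM} obtained an analogue of the Turull--Hartley--Isaacs theorem for centralizers of given rank, with a subscript exponential in $\alpha(A)$.

\begin{theo}\label{t2}
Let a finite group $A$ act coprimely on a finite soluble group $G$. If $C_G(A)$ has rank $r$, then the index of $F_{l(A)+2}(G)$ is bounded in terms of $|A|$ and $r$.
\end{theo}

Examples in \S\,6 show that neither subscript can be decreased for any $A\ne1$. Both theorems rest on Proposition~\ref{main}, which also gives our last theorem.

\begin{theo}\label{t3}
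Let a finite group $A$ act coprimely on a finite soluble group $G$. Then $A$ acts fixed-point-freely on at most $l(A)$ of the nontrivial factors $F_i(G)/F_{i-1}(G)$. In particular, $h(G)\le l(A)+\alpha(C_G(A))$.
\end{theo}

Turull \cite{Tu86,Tu90} proved the bound $h(G)\le\alpha(A)+\alpha(C_G(A))$ under the hypothesis that all subgroups of $A$ act with regular orbits. We need no hypothesis on orbits. In the extreme case $C_G(A)=1$, Theorems~\ref{t1} and~\ref{t3} reduce to the inequality $h(G)\le l(A)$ of the coprime Fitting height conjecture; see \cite{Be,Tu95} for its history and \cite{GE} for a recent account. We claim nothing about non-coprime actions.

The classification of finite simple groups allows us to drop the solubility of $G$.

\begin{coro}\label{c1}
If a finite group $A$ acts coprimely on any finite group $G$, then the index of $F_{l(A)}(G)$ is bounded in terms of $|A|$ and $|C_G(A)|$.
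\end{coro}

The scheme of the proof resembles a descent argument in the work of Khukhro, Shumyatsky and Traustason \cite{KST}, which builds on \cite{KS}. There an orbit of a cyclic group is carried down through the sections of the upper nonsoluble series. Either the orbit is \textit{pure}, meaning that its stabilizer acts trivially, or the next orbit is larger in a suitable ordering, and the latter can happen only boundedly often. We carry an orbit of $A$ down through the characters of the layers of a soluble group. A pure orbit produces fixed points, so at each fixed-point-free layer the stabilizer must shrink. The towers that we use are Turull's \cite{Tu84}. Obtaining regular modules from extraspecial groups goes back to Hall and Higman, Shult, Dade and Berger (see \cite{Tu95}). The control of chief factors with fixed points is due to Hartley and Isaacs \cite{HI}.

\section{Preliminaries}

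All groups are finite and act on the right. We write $H_\omega$ for the stabilizer of $\omega$ in $H$, and $H_{\omega,\omega'}=H_\omega\cap H_{\omega'}$. The regular character of $H$ is $\reg_H$. The \textit{depth} $d(H)$ of a subgroup $H\le A$ is the largest length of a chain of subgroups from $H$ to $A$. If $H\le K\le A$, then $d(H)\ge d(K)$, with equality only for $H=K$; and if $d(H)=d(K)+1$, then $H$ is maximal in $K$.

The usual properties of coprime actions are used freely. They include Glauberman's lemma: if $C$ acts coprimely on a soluble group $H$, then in any $HC$-set every $C$-invariant $H$-orbit contains a $C$-fixed point. The next lemma is a form of Glauberman's permutation isomorphism.

\begin{lemm}\label{real}
Let $C$ act coprimely on a soluble group $H$, let $\omega$ be a point of an $HC$-set, and let $\xi$ be a linear character of $H$ with $H_\omega\le\ker\xi$. Then $C_{\omega'}\le C_\xi$ for some $\omega'\in\omega H$.
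\end{lemm}

\begin{proof}
We can replace $C$ by the stabilizer of $\omega H$, and then assume that $C$ fixes $\omega$. There is a $C$-equivariant surjection from $\omega H$ onto $Y=H/H'H_\omega$, and $\xi\in\operatorname{Irr}(Y)$. Every subgroup $C_0\le C$ has $|Y:[Y,C_0]|$ fixed points both on $Y$ and on $\operatorname{Irr}(Y)$, so these $C$-sets are isomorphic. Choose $y\in Y$ with $C_y=C_\xi$, and let $\omega'$ be a preimage of $y$.
\end{proof}

Throughout this section $p$ and $q$ are distinct primes. Let $W$ be an elementary abelian $q$-group and $L$ an $\F_pW$-module. A \textit{$W$-block} of $L$ is a nonzero sum of all the irreducible submodules with a given kernel. The module is the direct sum of its blocks, and they are mutually orthogonal with respect to any invariant form.

\begin{lemm}\label{block}
Let a $\{p,q\}'$-group $C$ act on $W$, and let $L$ be an $\F_pWC$-module. Suppose that $y\ne0$ lies in a $W$-block and that $C_y$ does not fix pointwise some other block $L'$. Then $C_{y+y'}<C_y$ for some $y'\in L'$.
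\end{lemm}

\begin{proof}
Let $F\ne L'$ be the space of vectors of $L'$ fixed by $C_y$, and let $O=yC\cap L'$. Any $y'\in L'\setminus(F\cup O)$ will do, since $C_{y+y'}$ permutes the two components and cannot interchange them.

Suppose that $L'=F\cup O$. Then $L'$ is conjugate to another block, so $W$ induces on it a group of order $q$ that is semiregular on the nonzero vectors. The set $O$ is an orbit of $N_C(L')$. The span $F_0\le F$ of $L'\setminus O$ is a proper $N_C(L')$-invariant subspace, and therefore misses $O$. So $|O|=|L'|-|F_0|$, which is divisible by $p$ if $F_0\ne0$ and by $q$ otherwise. This is impossible.
\end{proof}

\begin{lemm}\label{max}
Let $T\ne1$ be a $p'$-group, not of prime order, with a faithful $\F_pT$-module $L$ in which every vector stabilizer is $T$ or is maximal in $T$. Then $|T|$ is odd, $Y=[L,T]$ is irreducible and not self-dual, and $T$ is generated by stabilizers of nonzero vectors of $Y$.
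\end{lemm}

\begin{proof}
The stabilizers $T_y$ for $0\ne y\in Y$ are maximal, and hence nontrivial. If $Y=Y_1\oplus Y_2$ with $Y_i\ne0$, then $T_{y_1}\cap T_{y_2}=T_{y_1+y_2}$ is maximal for all $0\ne y_i\in Y_i$. All these stabilizers then coincide and act trivially on $Y$, a contradiction. So $Y$ is irreducible. Each $T_y$ is therefore core-free and self-normalizing, and together they generate $T$. An involution would invert some $y\ne0$ and so lie in $N_T(T_y)\setminus T_y$. Hence $|T|$ is odd, and $T$ is soluble by the Feit--Thompson theorem.

A minimal normal subgroup $M$ of $T$ complements every $T_y$. It is thus semiregular on $Y\setminus\{0\}$ and has prime order, and $T$ is a Frobenius group whose $|M|$ complements are the $T_y$. Put $t=|T_y|\ge3$ and $u=|C_Y(T_y)|$. Since $C_Y(M)=0$, the module $Y$ is free over $T_y$, and $|Y|=u^t$. Counting nonzero vectors gives $|M|=(u^t-1)/(u-1)>|Y|^{1/2}+1$. Every nonzero $M$-submodule has more than $|M|$ elements, so $Y$ is irreducible for $M$. If it were self-dual, then $|M|$ would divide $|Y|^{1/2}+1$.
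\end{proof}

A subspace $L$ of a symplectic $\F_p$-space $X$ is \textit{coisotropic} if $L^\perp\le L$. If a $p'$-group of isometries normalizes such an $L$, then the module $X$ embeds in $L\oplus L^*$. In particular, the group is trivial on $X$ if it is trivial on $L$.

Now let $\tilde X$ be an extraspecial $p$-group, let $X=\tilde X/Z(\tilde X)$, and let a $p'$-group $H$ act on $\tilde X$ centralizing its centre. A faithful irreducible character $\theta$ of $\tilde X$ has a unique extension to $\tilde XH$ whose determinant is trivial on $H$. Its restriction to $H$ is the \textit{Weil character} $\chi_X$. We collect its standard properties; see \cite{Is73}, \cite[Ch.~6]{Is} and \cite[V.17.13]{Hu}.

\begin{lemm}\label{weil}
{\rm(a)} The character $\chi_X$ is rational and independent of $\theta$, its kernel contains $C_H(X)$, and $\chi_X(g)^2=|C_X(g)|$. If $g$ has prime order $q$, then $\chi_X(g)\equiv\chi_X(1)$ modulo $q$, and modulo $4$ if $q=2$; so $\chi_X(g)$ is determined by $q$ and $|C_X(g)|$.

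{\rm(b)} Any character of $\tilde XH$ that restricts on $\tilde X$ to a multiple of $\theta$ restricts on $H$ to $\chi_X\psi$ for some character $\psi$.

{\rm(c)} If $H\ne1$ is cyclic and semiregular on $X\setminus\{0\}$, then $\chi_X=k\reg_H\pm\nu$, where $k\ge1$ and $\nu$ is linear with $\nu^2=1$. In particular, $|H|$ divides $|X|^{1/2}\pm1$.

{\rm(d)} If $|H|$ is odd and $X=Y\oplus Y'$ with $Y,Y'$ invariant and totally isotropic, then $\chi_X$ is the permutation character of $H$ on $Y$.
\end{lemm}

(For (d), induce an $H$-invariant character from the preimage of $Y'$.)

Let $E$ be an extraspecial $q$-group of order $qm^2$, of exponent $q$ if $q$ is odd. We call the pair $(E,p)$ \textit{large} if $m\notin\{2,4\}$, and $p\ge5$ whenever $m\in\{3,8\}$. Let $L\ne0$ be an $\F_pE$-module with $C_L(Z(E))=0$. Then $|L|\ge4^m$ for odd $q$, and $|L|\ge p^m$ for $q=2$. A noncentral element $g$ of order $q$ has $|C_L(g)|=|L|^{1/q}$, since $L$ is the direct sum of the conjugate subspaces $C_L(gz)$ for $z\in Z(E)$. An element of order $4$ has $C_L(g)=0$.

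\begin{lemm}\label{good}
Let $E$ and $L$ be as above with $(E,p)$ large, and let $\xi\ne1$ be a linear character of $E$. Call $y\in L$ \emph{good} if $E_y\le\ker\xi$. Then good vectors exist. Suppose further that $L$ is an $ET$-module, where the $\{p,q\}'$-group $T$ centralizes $Z(E)$ and fixes $\xi$. If the $E$-orbit of every good vector is $T$-invariant, then $T$ is trivial on $L$.
\end{lemm}

\begin{proof}
Put $\phi=|L|^{(q-1)/(2q)}$, so that $\phi\ge4^{m/3}$ for odd $q$ and $\phi\ge p^{m/4}$ for $q=2$. Every noncentral $g\in E$ has $|[L,g]|\ge\phi^2$. The elements outside $\ker\xi$ generate at most $m^2$ cyclic subgroups. So the proportion of vectors that are not good is at most $m^2/\phi^2\le9/16$.

Let $a\in T$ be nontrivial on $L$. By Glauberman's lemma, the proportion of vectors with $a$-invariant orbit is at most $|E:C_E(a)|/|[L,a]|$. If $a$ centralizes $E$, then $[L,a]$ is an $E$-module and this proportion is at most $1/64$. Otherwise some $[a,g]$ is noncentral, whence $|[L,a]|\ge\phi$. Since $a$ fixes $\xi$, the space $C_E(a)/Z(E)$ is nonzero and nondegenerate, so $m\ge q^2$ and $|E:C_E(a)|\le m^2/q^2$. The two proportions then add up to at most $m^2/\phi^2+m^2/(q^2\phi)$. This is at most $81/4096+9/64$ for odd $q$, at most $64/625+16/25$ for $m=8$, and at most $256/6561+64/81$ for $q=2$ and $m\ge16$. In all cases the sum is less than $1$, so some good vector has an orbit moved by $a$.
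\end{proof}

\begin{lemm}\label{weight}
Let $(E,p)$ be large, and let a $\{p,q\}'$-group $N$ act on $E$. Let $EN$ act on an extraspecial $p$-group $\tilde U$, centralizing its centre, so that $N$ is faithful on $U=\tilde U/Z(\tilde U)$ and $C_U(Z(E))=0$. Let $\xi\ne1$ be a linear character of $E$, and put $T=N_\xi$. Suppose that either

{\rm(a)} $C_T(Z(E))=1$, or

{\rm(b)} $T$ is a proper normal subgroup of $N$ of prime order, $[E,T]=1$, and $C_U(T)=0$.

\noindent Then $\chi_U|_N$ contains $\reg_N$.
\end{lemm}

\begin{proof}
Write $\chi=\chi_U$ and $\Delta=\chi(1)=|U|^{1/2}$. The $\xi$-eigenspace of $E$ affords the character
$$\kappa(a)=|E|^{-1}\sum_{g\in E}\overline{\xi(g)}\chi(ga)\qquad(a\in T)$$
of $T$. Since $\chi|_N$ contains $\kappa^N$, it suffices to show that $\kappa$ contains $\reg_T$.

First we show that $\kappa(1)>0$. By Lemma~\ref{weil}(a), $\chi$ has one and the same value $\pm\Delta^{1/q}$ on all noncentral elements of order $q$, and has values $\pm1$ on the other nontrivial elements of $E$. For odd $q$ this gives
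\begin{equation}\label{e1}
qm^2\kappa(1)\ge\Delta-q\Delta^{1/q}-(q-1).
\end{equation}
Here $\Delta^{1/q}\ge2$ is an integer, so the right side is positive unless $q=3$ and $\Delta=8$. In that case $m=3$ and $p=2$, which is excluded. For $q=2$, the sum of $\xi$ over the singular vectors of the quadratic space $E/Z(E)$ is $\pm m/2$. Its sum over the noncentral involutions thus has modulus at most $m+2$. Hence $2m^2\kappa(1)\ge\Delta-(m+2)\Delta^{1/2}-2m^2$, which is positive because $\Delta^{1/2}\ge p^{m/4}\ge3m$.

Assume (a) with $\tau=|T|>1$. Then $q$ is odd and $T$ is cyclic of order dividing $q-1$. It permutes semiregularly the eigenspaces of $Z(E)$ in $U\otimes\overline{\F}_p$, whose dimensions are multiples of $m$. Hence $|C_U(ga)|\le\Delta$ for $1\ne a\in T$ and $g\in E$, and so $|\kappa(a)|\le\Delta^{1/2}$. Moreover, $\dim C_U(T)=\dim U/\tau$ is even and divisible by $m$. Therefore
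$$\Delta^{1/2}\ge p^{\tau m/2}\ge(\tau-1)m^3+2m.$$
For the last inequality, note that if $\tau=2$, then $p\ge3$, and $p\ge5$ for $m=3$; if $\tau=3$, then $m\ge7$; and if $\tau\ge4$, then $m\ge5$. By \eqref{e1},
$$qm^2\kappa(1)>\Delta-2q\Delta^{1/2}\ge(\tau-1)qm^2\Delta^{1/2}.$$
So $\kappa(1)>\sum_{a\ne1}|\kappa(a)|$, and $\kappa$ contains every linear character of $T$.

Assume (b), and let $1\ne a\in T$. No element $ga$ fixes a nonzero vector of $U$, so $\chi(ga)=\pm1$. The value $\kappa(a)$ lies in the $q$th and in the $|T|$th cyclotomic fields, so it is an integer. If it is nonzero, then $\chi(ga)=\kappa(a)\xi(g)$ for all $g$. But for $b\in N$ rationality gives $\chi(ga)=\chi(g^ba^b)=\chi(g^ba)$. Then $N$ fixes $\xi$, contrary to $T\ne N$. Thus $\kappa$ is a positive multiple of $\reg_T$.
\end{proof}

Finally we recall Turull's towers. Let $P_1,\dots,P_h$ be $A$-invariant subgroups of $G$ such that $P_i$ is a $p_i$-group, $p_i\ne p_{i+1}$, and $P_i$ normalizes $P_j$ for $i<j$. Put
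$$G_i=P_1\cdots P_i,\quad \bar P_h=P_h,\quad \bar P_i=P_i/C_{P_i}(\bar P_{i+1}),\quad V_i=\bar P_i/\Phi(\bar P_i),$$
with $G_0=1$. If $A$ acts coprimely on a soluble group $G\ne1$, then there is such a sequence with $h=h(G)$ and $\bar P_1\ne1$ \cite[\S\,1]{Tu84}. We call it a \textit{tower of $G$} if $\sum|P_i|$ is minimal subject to these conditions, and we call the $V_i$ its \textit{layers}.

\begin{lemm}\label{tower}
A tower of $G$ has the following properties.

{\rm(a)} $[P_{i+1},P_i]=P_{i+1}$.

{\rm(b)} $V_i$ is an irreducible $G_{i-1}A$-module, and every proper $G_{i-1}A$-invariant subgroup of $P_i$ has trivial image in $V_i$.

{\rm(c)} $\bar P_1$ is elementary abelian. For $i\ge2$, the group $\bar P_i$ is elementary abelian or special, of exponent $p_i$ if $p_i$ is odd; moreover, $P_{i-1}$ centralizes $\Phi(\bar P_i)$ and $C_{V_i}(P_{i-1})=0$.

{\rm(d)} $V_i$ is an $A$-invariant section of $F_{h-i+1}(G)/F_{h-i}(G)$.
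\end{lemm}

\begin{proof}
The condition $\bar P_1\ne1$ means that $[P_h,[P_{h-1},\dots,[P_2,P_1]\dots]]\ne1$. It survives if we successively replace $P_{i+1}$ by $[P_{i+1},P_i]$, which gives (a). By minimality, the image in $\bar P_i$ of a proper $G_{i-1}A$-invariant subgroup of $P_i$ is trivial if $i=1$, and is centralized by $P_{i-1}$ if $i\ge2$. Since $C_{V_i}(P_{i-1})=0$ by (a), we obtain (b).

For $i\ge2$ the subgroup $\Phi(\bar P_i)$ is centralized by $P_{i-1}$, hence by $[\bar P_i,P_{i-1}]=\bar P_i$. It equals $\bar P_i'$, because $P_{i-1}$ has no fixed points on $\bar P_i/\bar P_i'$. If it is nontrivial, it is the centre by (b). For odd $p_i$ the $p_i$th power map is a $P_{i-1}$-equivariant homomorphism into $\Phi(\bar P_i)$, and so is trivial. This proves (c).

By (a), if $P_i\le F_j(G)$, then $P_{i+1}\le F_{j-1}(G)$. Thus $P_i$ lies in $F_{h-i+1}(G)$ but not in $F_{h-i}(G)$, and (d) follows from (b).
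\end{proof}

\section{Fixed-point-free layers}

In this section we prove Theorem~\ref{t3} by way of the following proposition, which is also the basis of the next two sections.

\begin{prop}\label{main}
Let $A$ act coprimely on a soluble group $G\ne1$. Then at most $l(A)$ layers $V_i$ of a tower of $G$ satisfy $C_{V_i}(A)=0$.
\end{prop}

We fix a tower and introduce some notation. Let $f(i)$ be the number of $j\le i$ with $C_{V_j}(A)=0$. We write $V_i^*=\operatorname{Irr}(V_i)$ additively, and regard its elements as characters of $P_i$. Let $Z_i$ be the centre of $\bar P_i$. It is elementary abelian, and $C_{V_{i+1}}(Z_i)=0$ by irreducibility.

A \textit{site of level $i<h$} is a nontrivial linear character $\lambda$ of $Z_i$. We identify complex roots of unity of order prime to $p_{i+1}$ with those in $\overline{\F}_{p_{i+1}}$, and let $M(\lambda)$ be the $\lambda$-eigenspace in $V_{i+1}^*\otimes\overline{\F}_{p_{i+1}}$. The site \textit{occurs} in $w\in V_{i+1}^*$ if $w$ has a nonzero component in $M(\lambda)$. Then $(Z_i)_w\le\ker\lambda$, and $\lambda$ occurs in all vectors of the orbit $w\bar P_i$. Some site occurs in every $w\ne0$.

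Let $X(\lambda)\le V_i^*$ be the annihilator of the radical of the form $\lambda([x,y])$ on $V_i$, and let $B(\lambda)=C_{A_\lambda}(X(\lambda))$. If $\bar P_i$ is abelian, then $\lambda\in V_i^*$, $X(\lambda)=0$, and $B(\lambda)=A_\lambda$. Otherwise $P_{i-1}$ fixes $\lambda$, and the form identifies $X(\lambda)$ with the quotient of $V_i$ by the radical. Thus $X(\lambda)$ is a nonzero symplectic $P_{i-1}A_\lambda$-module. The preimage in $\bar P_i/\ker\lambda$ of an invariant complement to the radical is an extraspecial group $\tilde X(\lambda)$. It defines Weil characters for $X(\lambda)$ and its nondegenerate subspaces. We use the same group for all nontrivial powers of $\lambda$.

\begin{lemm}\label{cliff}
Let $\lambda$ be a site of level $i$, let $C_{V_{i+1}}(A)=0$, and let $T\le A_\lambda$. Suppose that either $T=A_\lambda$, or there are a nonzero nondegenerate $A_\lambda$-invariant subspace $U\le X(\lambda)$ and a character $\varphi$ of $T$ such that $\chi_U|_{A_\lambda}$ contains $\varphi^{A_\lambda}$, while $\varphi$ contains every irreducible constituent of $\chi_U|_T$. Then $T$ fixes no nonzero vector of $M(\lambda)$.
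\end{lemm}

\begin{proof}
If $A_\lambda$ fixed a nonzero vector of $M(\lambda)$, the sum of its distinct images under $A$ would be a nonzero $A$-fixed vector. This settles the first case. In the second, the group $\tilde X(\lambda)A_\lambda$ has order prime to $p_{i+1}$. By Lemma~\ref{weil}(b), the Brauer character of $A_\lambda$ on $M(\lambda)$ has the form $\chi_U\psi$. If $(\chi_U\psi)|_T$ contains $1_T$, then so does $\varphi\psi|_T$. Then $\varphi^{A_\lambda}\psi$, and hence $\chi_U\psi$, contains $1_{A_\lambda}$, contrary to the first case.
\end{proof}

We call a site $\lambda$ of level $i$ \textit{deep} if one of the following holds:
\begin{itemize}
\item[(D1)] $d(A_{\lambda,\xi})>f(i)$ for some $\xi\in X(\lambda)$;
\item[(D2)] $d(B(\lambda))\ge f(i)$ and, if $X(\lambda)\ne0$, then $\chi_{X(\lambda)}|_{A_\lambda}$ contains $\reg_{A_\lambda/B(\lambda)}$ and $A_\xi=B(\lambda)$ for some $\xi\in X(\lambda)$.
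\end{itemize}
For abelian $\bar P_i$ this just means that $d(A_\lambda)\ge f(i)$.

The passage through an abelian $\bar P_i$ will be immediate from Lemma~\ref{real}. The nonabelian case is studied under the following hypothesis.

\begin{hypo}\label{hyp}
The group $\bar P_i$ is nonabelian, $\lambda$ is a site of level $i$, and $\mu$ is a deep site of level $i-1$ with $U=C_{X(\lambda)}(\ker\mu)\ne0$. We write
$$X=X(\lambda),\quad D=A_\lambda,\quad B=B(\mu),\quad n=f(i),$$
$$P=P_{i-1},\quad R=\bar P_{i-1},\quad Z=Z_{i-1},\quad p=p_i,\quad q=p_{i-1}.$$
\end{hypo}

Note that $U$ is a $Z$-block of $X$, and so is nondegenerate.

\begin{lemm}\label{dich}
Assume Hypothesis~\ref{hyp}. There is $\xi_1\in X(\mu)$, nonzero if $A_\mu\ne B$, such that either
\begin{itemize}
\item[(S1)] $d(A_{\mu,\xi_1})\ge n$, or
\item[(S2)] $A_{\mu,\xi_1}=B$ has depth $n-1$ and fixes no nonzero vector of $U$, and $A_{\xi_1}=B$ if $A_\mu\ne B$.
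\end{itemize}
Moreover, $C_D(U)\le B$ and $d(C_D(U))\ge n$. If $A_\mu\ne B$, then $(\tilde X(\mu),p)$ is large.
\end{lemm}

\begin{proof}
If (S1) holds for some $\xi_1$, we can take $\xi_1\ne0$ when $X(\mu)\ne0$. Otherwise (D1) fails for $\mu$, because $n\le f(i-1)+1$. So (D2) holds, $B=A_{\mu,\xi_1}$ for a suitable $\xi_1$, and $f(i-1)\le d(B)<n$. In particular, $C_{V_i}(A)=0$. Lemma~\ref{cliff}, applied to the nontrivial powers of $\mu$ with $T=B$ and $\varphi=1$, now gives (S2).

The group $C_D(U)$ centralizes $R/C_R(U)$, and $C_Z(U)=\ker\mu$. Hence it fixes $\mu$ and centralizes $X(\mu)$. So $C_D(U)\le B$, with strict inclusion in case (S2), and $d(C_D(U))\ge n$.

Let $A_\mu\ne B$ and $|X(\mu)|=m^2$. Then $A_\mu$ induces on $X(\mu)$ an isometry $a$ of prime order $t\ne p,q$. If $m=3$, then $t=2$ and $p\ge5$. Let $q=2$ and $m\le8$. The group $P_{i-2}$ induces on $X(\mu)$ an $s$-group $S$ without nonzero fixed vectors, where $s\ne2,t$, and $a$ normalizes $S$. If $a$ centralized $S$, some cyclic group of order $st\ge15$ would act semiregularly on a nonzero nondegenerate subspace of $[X(\mu),a]$. This contradicts Lemma~\ref{weil}(c). The Sylow subgroups of odd order of $Sp_6(2)$ are $C_3\wr C_3$, $C_5$ and $C_7$. A nontrivial action of $a$ on $S$ therefore forces $|S|=7$ and $t=3$. Then $m=8$ and $p\ge5$.
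\end{proof}

The next proposition describes what happens when the stabilizers fail to shrink.

\begin{prop}\label{orb}
Assume Hypothesis~\ref{hyp}. Let $\Omega$ be a $PD$-set, let $\omega\mapsto L_\omega$ be an equivariant map from $\Omega$ to the set of coisotropic subspaces of $X$, and let $\omega_0\in\Omega$. Suppose that either
\begin{itemize}
\item[(I)] $P_{\omega_0}\le\ker\xi_0$ for some $\xi_0\in X(\mu)$ with $d(A_{\mu,\xi_0})\ge n-1$, where $\xi_0\ne0$ unless $A_\mu=B$; or
\item[(II)] $A_\mu\ne B$, and $P_{\omega_0}$ lies in the kernel of no nonzero element of $X(\mu)$.
\end{itemize}
Suppose also that
\begin{equation}\label{tight}
d(D_{\omega,y})\le n\qquad\text{for all }\omega\in\omega_0P\text{ and }y\in L_\omega.
\end{equation}
Then equality holds in \eqref{tight} for some pair, and one of the following occurs.

{\rm(i)} $B(\lambda)=C_D(U)$, and this group has depth $n$ and fixes a point of $\omega_0P$.

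{\rm(ii)} $A_\mu=B\le D$, and $B$ fixes a point $\omega\in\omega_0P$ with $L_\omega\ne X$. The group $D$ normalizes $U$, and $B$ induces on $U$ a group of odd order. Also $U=Y\oplus Y'$ for non-isomorphic, irreducible, totally isotropic $B$-submodules $Y,Y'$.
\end{prop}

If $A_\mu=B$, then (I) always holds with $\xi_0=0$, by Lemma~\ref{dich}.

\begin{proof}
Let $\hat Z$ be the preimage of $Z$ in $P$. Choose $\omega\in\omega_0P$, and let $C$ be the stabilizer in $D$ of the orbit $\omega\hat Z$. In case (I) we can arrange that $C$ fixes $\xi_0$, by Lemma~\ref{real} applied to the set of $\hat Z$-orbits. By Glauberman's lemma we can also assume that $C$ fixes $\omega$.

Let $W$ be the image of $\hat Z_\omega$ in $Z$, and let $X_1$ be the $W$-block of $X$ containing $U$. Put
$$L_1=L_\omega\cap X_1,\qquad T=C\cap A_\mu.$$
Since $L_\omega$ is $W$-invariant, $L_1$ is coisotropic in $X_1$. The group $T$ normalizes $X_1$ and $L_1$, and commutes with $W$ on $X_1$.

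\smallskip
\textit{Step 1. If $0\ne y\in L_1$, then $d(T_y)\le n$. If $d(T_y)=n$, then $T_y$ is one of the stabilizers in \eqref{tight} and is trivial on $X_1^\perp$.}

The stabilizer of the pair $(\omega,y)$ in $\hat Z$ lies in $\ker\mu$. By Lemma~\ref{real} there is $z\in\hat Z$ with $D_{\omega z,yz}\le A_\mu$, so that $D_{\omega z,yz}\le T$. An element $a$ of this group fixes $\omega$ and preserves the $\hat Z$-orbit of $(\omega,y)$. Hence $ya\in yW$. As $a$ commutes with $W$ on $L_1$ and has order prime to $q$, it follows that $ya=y$. Thus $D_{\omega z,yz}\le T_y$, and $d(T_y)\le n$.

If $d(T_y)=n$, then $T_y=D_{\omega z,yz}$. Apply Lemma~\ref{block} to the action of $WD_{\omega z}$ on $L_{\omega z}$ and the vector $yz$. In view of \eqref{tight}, it shows that $T_y$ is trivial on $L_{\omega z}\cap X_1^\perp$. This subspace is coisotropic in $X_1^\perp$, and Step~1 is proved.

\smallskip
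To obtain (i), it now suffices to find $0\ne y\in L_1$ such that
\begin{equation}\label{goal}
d(T_y)=n\quad\text{and}\quad T_y\text{ is trivial on }L_1.
\end{equation}
Indeed, then $T_y$ is trivial on both $X_1$ and $X_1^\perp$, so $T_y\le B(\lambda)\le C_D(U)$. These groups coincide because $d(C_D(U))\ge n$.

\smallskip
\textit{Step 2. Case} (I). Here $T\le A_{\mu,\xi_0}$. If $d(T)\ge n$, then $T_y=T$ for all $y$ by Step~1, and \eqref{goal} holds. So let $T=A_{\mu,\xi_0}$ and $d(T)=n-1$. Then $T$ is nontrivial on $U$ by Lemma~\ref{dich}, hence on $L_1$, and each $T_y$ is $T$ or maximal in $T$. If $T/C_T(L_1)$ has prime order, any $y$ not fixed by $T$ satisfies \eqref{goal}.

Otherwise Lemma~\ref{max} applies: $Y=[L_1,T]$ is irreducible and not self-dual. The module $[X_1,T]$ is self-dual and embeds in $Y\oplus Y^*$. So $[X_1,T]=Y\oplus Y'$ with $Y'\cong Y^*$, and both summands are totally isotropic. Its nonzero nondegenerate submodule $[U,T]$ must be the whole of it. In particular, $\operatorname{End}_T[U,T]$ is commutative.

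If $\xi_0\ne0$, then $C_{X(\mu)}(T)$ is nonzero and nondegenerate. Then $C_R(T)$ contains two elements whose commutator is outside $\ker\mu$, and they induce non-commuting $T$-endomorphisms of $[U,T]$. Hence $\xi_0=0$ and $T=A_\mu=B$. As $d(B)=n-1$, we are in case (S2), and $U=[U,B]=Y\oplus Y'$. Also $Y'\not\le L_\omega$.

The groups $T_y$ for $0\ne y\in Y$ have depth $n$ and generate $B$. By Step~1, $[X,B]=U$. If $a\in D$ and $Ua\ne U$, then $B^a\le C_D(U)<B$, which is absurd. So (ii) holds.

\smallskip
\textit{Step 3. Case} (II). Let $R_1$ be the image of $P_\omega$ in $R$, so that $R_1\cap Z=W$. The space $R_1/W$ maps onto the quotient of $V_{i-1}$ by the radical of $\mu$. Choose a $T$-invariant complement to the kernel of this map. Its preimage $E$ in $R_1/(W\cap\ker\mu)$ is extraspecial, and the linear characters of $E$ are the restrictions of the elements of $X(\mu)$. The group $E$ acts on $L_1$, its centre has no nonzero fixed vectors, and $(E,p)$ is large.

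We use Lemma~\ref{good} with $\xi=\xi_1$. For each good $y\in L_1$, Lemma~\ref{real} gives $y'\in yE$ with $T_{y'}\le A_{\mu,\xi_1}$. In case (S1), Step~1 forces $T_{y'}=A_{\mu,\xi_1}$, of depth $n$. This group thus preserves the orbit of every good vector. It is trivial on $L_1$ by Lemma~\ref{good}, and \eqref{goal} holds.

In case (S2) put $T^*=T\cap B$. This group centralizes $E$, so $T_{y'}=T^*_{y'}=T^*_y$, and $T^*_y$ is the pointwise stabilizer in $T^*$ of the $E$-module generated by $y$. By Step~1, $d(T^*_y)\le n$ for all good $y$. If $T^*=B$, then $T^*$ is nontrivial on $U$, hence on $L_1$. So in any case there is an irreducible $E$-submodule $I\le L_1$ with $C_{T^*}(I)<B$. Take a good $y\in I$. Then $d(T^*_y)=n$.

Suppose that $T^*_y$ does not centralize some irreducible $E$-submodule $I_2\le L_1$. As $E$ is nonabelian, $I_2$ has dimension at least $2$ over its endomorphism field. So some $y_2\in I_2$ is not the image of $y$ under any homomorphism $I\to I_2$. Then $y+y_2$ is good and generates $I\oplus I_2$. Hence $T^*_{y+y_2}<T^*_y$, a contradiction. Thus $y'$ satisfies \eqref{goal}.
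\end{proof}

\begin{prop}\label{char}
In case {\rm(i)} of Proposition~\ref{orb}, $\chi_X|_D$ contains $\reg_{D/B(\lambda)}$. In case {\rm(ii)}, the subgroup $T=B$ satisfies one of the two alternatives of Lemma~\ref{cliff}.
\end{prop}

\begin{proof}
Assume (i). Put $N=N_D(U)/B(\lambda)$, and let $N_0$ be the image of $D\cap B$, a normal subgroup of $N$. In case (S1), comparing depths gives $B(\lambda)=A_{\mu,\xi_1}$, so $N_{\mu,\xi_1}=N_0=1$. In case (S2), $B(\lambda)$ is maximal in $B$. Then either $N_0=1$, or $N_0=B/B(\lambda)$ has prime order and $C_U(N_0)=0$.

We claim that $\chi_U|_N$ contains $\reg_N$. Suppose first that $N_\mu=N_0$. The cyclic group $(Z/\ker\mu)\times N_0$ is semiregular on $U\setminus\{0\}$, so $\chi_U$ restricts to it as $k\reg\pm\nu$. Choose a character $\zeta\ne\nu|_Z$ of $Z/\ker\mu$. Its stabilizer in $N$ is $N_0$: for odd $q$ we have $\nu|_Z=1$, and for $q=2$ we have $N=N_\mu$. The $\zeta$-eigenspace affords $k\reg_{N_0}$, and the claim follows by inducing to $N$.

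Suppose now that $N_\mu\ne N_0$. Then $A_\mu\ne B$. Let $E$ be the preimage in $R/\ker\mu$ of an $N_D(U)$-invariant complement to the radical of $\mu$. It is faithful on $U$, so $N$ acts on it. In case (S2) we have $N_{\xi_1}=N_0\ne N$. Thus in both cases Lemma~\ref{weight} applies with $\xi=\xi_1$ and proves the claim.

Since $\chi_U(1)$ is divisible by $p$ and $|N|$ is not, $\chi_U|_N\ne\reg_N$. Consider the module affording the extension of $\theta$ to $\tilde X(\lambda)D$. The preimages of the $Z$-blocks of $X$ span commuting matrix algebras, whose tensor product is the full endomorphism algebra of this module. By the claim, the algebra corresponding to $U$ contains nonzero idempotents $e_1,e_2$ such that $e_2$ is $N$-invariant, $e_1e_2=e_2e_1=0$, and $e_1e_1^a=0$ for $1\ne a\in N$. Put
$$e=e_1\prod_t e_2^{\,t},$$
where $t$ runs over representatives of the nontrivial right cosets of $N_D(U)$ in $D$. Then $e\ne0$. If $a\in D\setminus N_D(U)$, the factor of $e^a$ corresponding to $U$ is $e_2$. Hence $ee^a=0$ for all $a\in D\setminus B(\lambda)$. The images of the conjugates of $e$ thus form a direct sum permuted regularly by $D/B(\lambda)$, as required.

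Assume (ii). If $q=2$, then $D=D_\mu=B$. Let $q$ be odd. The group $(Z/\ker\mu)\times(B/C_B(U))$ has odd order and normalizes $Y$ and $Y'$. By Lemma~\ref{weil}(d), $\chi_U$ restricts to it as the permutation character on $Y$. An element of $B$ that preserves a $Z$-orbit in $Y$ fixes it pointwise. Therefore the $\mu$-eigenspace affords the permutation character $\varphi$ of $B$ on the $Z$-orbits in $Y\setminus\{0\}$, and $\chi_U|_B=1+q\varphi$. So $\varphi$ contains every constituent of $\chi_U|_B$. As $D_\mu=B$, the character $\chi_U|_D$ contains $\varphi^D$.
\end{proof}

\begin{prop}\label{deep}
Under Hypothesis~\ref{hyp}, the site $\lambda$ is deep.
\end{prop}

\begin{proof}
Suppose that (D1) fails. Apply Proposition~\ref{orb} with $\Omega$ a single point and $L_\omega=X$. Case (ii) is excluded, so $d(B(\lambda))=n$, and Proposition~\ref{char} gives the regular character required in (D2). It remains to find $y\in X$ with $A_y=B(\lambda)$.

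There is $0\ne y\in U$ with $A_{\mu,y}\le A_{\mu,\xi_1}$. This is trivial if $A_\mu=B$, and otherwise follows from Lemmas~\ref{good} and~\ref{real} applied to $\tilde X(\mu)$ and $A_\mu$. Replacing $y$ by an element of $yZ$ does not change $A_{\mu,y}$, so by Lemma~\ref{real} we can assume that $A_y\le A_\mu$. Then $A_y\le A_{\mu,\xi_1}$, and the inclusion is strict in case (S2). Hence $d(A_y)\ge n$. Since $B(\lambda)\le A_y$, the two groups are equal.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{main}]
We prove the following statement by induction on $k$.

\smallskip
\textit{Let $0\ne w\in V_k^*$ and, if $k\ge2$, let $\lambda$ be a site occurring in $w$. Then there is $g\in G_{k-1}$ such that $d(A_{wg})\ge f(k)$ and, if $k\ge2$, the site $\lambda g$ is deep.}
\smallskip

For $k=h$ this gives $f(h)\le l(A)$. For $k=1$ it is clear. Let $k\ge2$, and put $Q=\bar P_{k-1}$ and $n=f(k-1)$. We are free to replace $w$, $\lambda$, and any objects chosen with them by their images under an element of $G_{k-1}$.

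Suppose that $Q$ is abelian. By induction applied to $\lambda\in V_{k-1}^*$, we can assume that $d(A_\lambda)\ge n$, so that $\lambda$ is deep. Lemma~\ref{real} gives $w'\in wQ$ with $A_{w'}\le A_\lambda$. The group $A_{w'}$ fixes the nonzero component of $w'$ in $M(\lambda)$. If $f(k)=n+1$, then $A_{w'}<A_\lambda$ by Lemma~\ref{cliff}. In either case $d(A_{w'})\ge f(k)$.

Now let $Q$ be nonabelian, so that $k\ge3$. Choose a site $\mu$ of level $k-2$ with $C_{X(\lambda)}(\ker\mu)\ne0$, and put $P=P_{k-2}$ and $\omega_0=wQ$. If $\bar P_{k-2}$ is abelian, we can assume by induction that $\mu$ is deep. Otherwise choose $0\ne\xi_0\in X(\mu)$, with $P_{\omega_0}\le\ker\xi_0$ if this is possible, and choose a site $\mu'$ occurring in $\xi_0$. By induction we can assume that $d(A_{\xi_0})\ge f(k-2)\ge n-1$ and that $\mu'$ is deep. Then $\mu$ is deep by Proposition~\ref{deep}.

Thus Hypothesis~\ref{hyp} holds with $i=k-1$, and one of (I), (II) holds for $\omega_0$. The site $\lambda$ is deep by Proposition~\ref{deep}. It is fixed by $P$ and $Q$, which are the only groups that we apply from now on.

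Let $\Omega$ be the set of $Q$-orbits of vectors in which $\lambda$ occurs. For $\omega=w'Q$, let $L_\omega$ consist of those $y\in X$ that are trivial on $Q_{w'}$. This subspace depends only on $\omega$. It is coisotropic, because $[Q_{w'},Q_{w'}]\le(Z_{k-1})_{w'}\le\ker\lambda$.

Let $y\in L_\omega$. By Lemma~\ref{real}, some $Z_{k-1}$-orbit in $\omega$ has its stabilizer in $A$ contained in $A_y$. By the same lemma, some vector $w'$ of that orbit has $A_{w'}\le A_\lambda$. Hence
$$A_{w'}\le D_{\omega,y}\qquad\text{for some }w'\in\omega.$$
So we are done if \eqref{tight} fails. If it holds, then by Proposition~\ref{orb} we obtain $w'$ with $d(A_{w'})\ge n$, and we are done if $f(k)=n$.

In the remaining case \eqref{tight} holds and $C_{V_k}(A)=0$. Put $T=B(\lambda)$ in case (i) of Proposition~\ref{orb}, and $T=B$ in case (ii). Then $T$ fixes some $\omega\in\omega_0P$. By Glauberman's lemma it fixes a vector of $\omega$, and hence the nonzero component of that vector in $M(\lambda)$. This contradicts Proposition~\ref{char} and Lemma~\ref{cliff}.
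\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}]
By Lemma~\ref{tower}(d), each fixed-point-free factor of the Fitting series gives a fixed-point-free layer of a tower. By Proposition~\ref{main} there are at most $l(A)$ such factors. Each of the other factors contributes at least one prime to $|C_G(A)|$.
\end{proof}

\section{Centralizers of given order}

In this section we prove Theorem~\ref{t1} and Corollary~\ref{c1}. From now on $l=l(A)$. The next proposition takes care of the top layer of a tower.

\begin{prop}\label{top}
Let $A$ act coprimely on a soluble group $K$, and let $j\ge0$. Suppose that in every tower of every $A$-invariant subgroup of $K$, at most $j$ of the layers $V_i$ with $i\ge2$ have $C_{V_i}(A)\ne0$. Then $\bar K=K/F_{l+j}(K)$ satisfies
$$|\bar K|\le|C_{\bar K}(A)|^{2|A|+2}.$$
\end{prop}

\begin{proof}
By Proposition~\ref{main}, $h(K)\le l+j+1$, so $\bar K$ is nilpotent. Suppose that $A$ is fixed-point-free on a nontrivial invariant subgroup $\bar H\le\bar K$. Its preimage $H$ is subnormal in $K$, so $F_{l+j}(H)=F_{l+j}(K)$ and $h(H)=l+j+1$. In a tower of $H$ the layer $V_1$ is a section of $\bar H$. So at least $l+1$ layers are fixed-point-free, a contradiction. In particular, $A$ centralizes every invariant abelian subgroup $M$ of $\bar K$, since it is fixed-point-free on $[M,A]$.

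Let $P$ be a Sylow $p$-subgroup of $\bar K$, and put $Q=[P,A]$. Every characteristic abelian subgroup of $Q$ is centralized by $A$, and hence by $[Q,A]=Q$. So $Q$ has class at most $2$. If $Q'$ had exponent $p^e$ with $e\ge2$, the $p^{e-1}$th powers would generate a noncentral characteristic abelian subgroup. Thus $Q'$ and $Q/Z(Q)$ are elementary abelian, of orders $p^a$ and $p^b$, say. Also $Z(Q)\le C_P(A)$, and $A$ is fixed-point-free on $Q/Z(Q)$.

The conditions $[v,v^x]=1$ for $x\in A$ amount to $a|A|$ homogeneous quadratic equations in $v\in Q/Z(Q)$. A nonzero solution would give an invariant abelian subgroup not centralized by $A$. By the Chevalley--Warning theorem, $b\le2a|A|$. Therefore
$$|P|\le|C_P(A)|\,|Z(Q)|\,|Q'|^{2|A|}\le|C_P(A)|^{2|A|+2}.$$
Multiplying over all primes gives the result.
\end{proof}

We need two known theorems.

\begin{lemm}[{\cite[Theorem B]{HI}}]\label{HI}
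For every finite group $A$ there is a number $\delta=\delta(A)$ with the following property. If $A$ acts coprimely on a soluble group $G$, and $V$ is an irreducible $GA$-module in characteristic not dividing $|A|$ with $C_V(A)\ne0$, then $\dim V\le\delta\dim C_V(A)$.
\end{lemm}

\begin{lemm}[\cite{Pa,Wo}]\label{PW}
A soluble group with a faithful finite completely reducible module $V$ has order at most $|V|^{9/4}$.
\end{lemm}

Fix a series of $G$ whose factors are chief factors of $GA$. Call a factor \textit{bad} if $A$ has nontrivial fixed points on it. Consider a tower of an $A$-invariant subgroup of $G$. Let $N$ be the smallest term of the series containing $P_i$, and $N^-$ the term just below it. By Lemma~\ref{tower}(b), $V_i$ is a $G_{i-1}A$-section of $N/N^-$. Consequently,
\begin{equation}\label{bad}
\begin{gathered}
\text{if $i\ge2$ and $C_{V_i}(A)\ne0$, then $N/N^-$ is bad}\\
\text{and is not centralized by $P_{i-1}$.}
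\end{gathered}
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t1}]
Let $K$ be the intersection of the centralizers in $G$ of the bad factors $V$. The product of the numbers $|C_V(A)|$ is $|C_G(A)|$, and each $V$ is a completely reducible $G$-module. By Lemmas~\ref{HI} and~\ref{PW},
$$|G:K|\le\prod_V|V|^{9/4}\le|C_G(A)|^{9\delta/4}.$$
By \eqref{bad}, Proposition~\ref{top} applies to $K$ with $j=0$. Since $F_l(K)\le F_l(G)$, we can take $c(A)=9\delta/4+2|A|+2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c1}]
By Theorem~\ref{t1} it suffices to bound the index of the soluble radical, so let the radical be trivial. The socle is then a product of nonabelian simple groups $S_i$. Its fixed-point subgroup is a product of groups $C_{S_i}(N_A(S_i))$, one for each $A$-orbit.

By the classification \cite{GLS}, a nontrivial coprime group of automorphisms of a simple group is, up to conjugacy, a cyclic group of field automorphisms of a group of Lie type. Its fixed points form a group of the same type over the fixed field. Hence each $C_{S_i}(N_A(S_i))$ is nontrivial, and $|S_i|$ is bounded in terms of its order and $|A|$. So the socle has bounded order, and $G$ embeds in its automorphism group.
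\end{proof}

\section{Centralizers of given rank}

In this section we prove Theorem~\ref{t2}. Here ``bounded'' means bounded in terms of $|A|$ and $r$.

\begin{proof}[Proof of Theorem~\ref{t2}]
By Lemma~\ref{HI}, every bad factor has dimension at most $\delta r$. By Mal'cev's theorem \cite[Ch.~3]{We}, an irreducible soluble linear group has an abelian normal subgroup whose index is bounded in terms of the degree. So there is a bounded number $e$ such that the subgroup $G^e$ generated by all $e$th powers induces an abelian group on every bad factor. Thus $(G^e)'$ centralizes the bad factors. We take the chief series through $G^e$.

In a tower of $G^e$ we have $P_i\le(G^e)'$ for $i\ge2$, by Lemma~\ref{tower}(a). By \eqref{bad}, the layers $V_i$ with $i\ge3$ are fixed-point-free. Proposition~\ref{main} gives $h(G^e)\le l+2$, that is,
\begin{equation}\label{power}
G^e\le F_{l+2}(G).
\end{equation}

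A group of exponent dividing $e$ and rank at most $r$ has bounded order, since each of its Sylow subgroups does. So $C_{G/G^e}(A)$ has bounded order. Let $K$ be the intersection of the centralizers in $G$ of the bad factors above $G^e$. As in the proof of Theorem~\ref{t1}, the index $|G:K|$ is bounded.

Consider a tower of an $A$-invariant subgroup of $K$. Suppose that $C_{V_i}(A)\ne0$ for some $i\ge2$, and take the least such $i$. By \eqref{bad}, the corresponding bad factor is not centralized by $K$. So it lies below $G^e$, and $P_i\le G^e$. Then all of $P_{i+1},P_{i+2},\dots$ lie in $(G^e)'$. By \eqref{bad} again, the layers $V_{i+2},V_{i+3},\dots$ are fixed-point-free.

Therefore Proposition~\ref{top} applies to $K$ with $j=2$. The group $K/F_{l+2}(K)$ has exponent dividing $e$ by \eqref{power}, so its fixed-point subgroup has bounded order. Hence $|K:F_{l+2}(K)|$ is bounded, and so is $|G:F_{l+2}(G)|$.
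\end{proof}

\section{Examples}

In this section we show that the subscripts in Theorems~\ref{t1} and~\ref{t2} are optimal for every $A\ne1$. Groups as in the next lemma are well known (see \cite{Tu95}); we include a short construction.

\begin{lemm}\label{ex}
Let $B\le A$, and let $T$ be a soluble group of order prime to $|A|$. Then $B\times T$ acts on a soluble group $K$ of order prime to $|A|$ in such a way that $C_K(B)=1$ and $h(KT)\ge l(B)+h(T)$.
\end{lemm}

\begin{proof}
For $B=1$ take $K=1$. Otherwise choose $B_0<B$ with $l(B_0)=l(B)-1$, and a nonzero faithful $\F_qT$-module $M$ with $q\nmid|A||T|$. Then $h(MT)=h(T)+1$. Let $K_0$ be the group given by induction for $B_0$ and $MT$.

Form the product of $|B:B_0|$ copies of $K_0M$, with the action of $B$ induced from that of $B_0$ and the diagonal action of $T$. Let $K$ consist of the elements whose coordinates have images in $M$ with sum zero. The fixed points of $B$ in the product form the diagonal copy of $M$, which meets $K$ trivially. Finally, $KT$ maps onto $K_0MT$.
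\end{proof}

Taking $B=A$ and $T=1$, we obtain a soluble group $H$ of coprime order with $C_H(A)=1$ and $h(H)\ge l$. In the direct powers of $H$ the centralizer of $A$ is trivial, while the index of $F_{l-1}$ is unbounded. So Theorem~\ref{t1} is optimal.

For Theorem~\ref{t2}, choose distinct primes $p_1,q_1,\dots,p_n,q_n$ not dividing $|HA|$, with $q_i\equiv1\pmod{p_i}$. Let $Y_i$ be the base group of the regular wreath product of a nonabelian group of order $p_iq_i$ by $HA$. Put $G=Y_1H\times\dots\times Y_nH$, with $A$ acting diagonally. Then $C_G(A)\le Y_1\times\dots\times Y_n$ has rank at most $2|HA|$, independently of $n$. But $F_2(Y_iH)=Y_i$, so
$$G/F_{l+1}(G)\cong(H/F_{l-1}(H))^n.$$
This group has rank at least $n$. Thus with $l+1$ in place of $l+2$, not even the rank of the quotient is bounded.

\end{document}
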